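\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algorithmic}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\mypar}[1]{\medskip\noindent\textbf{#1}}

\title{Differentially Private Lipschitz Queries: A Fourth-Root Law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Many private analyses begin with a vector that one individual can move by at most one unit of Euclidean length. Linear queries to such a vector are well understood; however, the quantities of interest (distances, eigenvalues, optimal losses) are often only \emph{Lipschitz}. For $k$ Lipschitz queries in dimension $d$, the known mechanisms have error of order $\sqrt{\min\{k,d\}}$. We show that the correct exponent is $1/4$. First, we answer $k\ge\log(1/\delta)$ adaptively chosen queries under $(\epsilon,\delta)$-differential privacy with error $O(k^{1/4}\log^{3/4}(1/\delta)/\epsilon)$ in any dimension. The mechanism answers from a hidden copy of the input and moves that copy toward its own noisy answers. Second, we obtain error $\tilde O(d^{1/4}/\epsilon)$ with only logarithmic dependence on $k$. Last, we prove that the first bound is optimal up to a constant factor when $d\ge k$ and the second up to logarithmic factors when $d\le k$, even for queries fixed in advance. Under concentrated or Gaussian differential privacy the square root cannot be improved.
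\end{abstract}

\section{Introduction}

Euclidean sensitivity has been a basic tool of differential privacy since the introduction of the Gaussian mechanism~\cite{DKMMN06}. One maps the data to a vector $x\in\R^d$, such as a sum of features or a second-moment matrix, that no individual can move by more than $1$ in the $\ell_2$-norm. One then publishes $x$ with Gaussian noise. Any fixed linear query of unit norm can be read off the result with error that depends neither on $d$ nor on the number of queries.

Yet the questions asked about $x$ are often not linear. An analyst may want the distance from $x$ to a set, the top eigenvalue of a submatrix, or the least loss attainable by a family of predictors. These are \emph{Lipschitz} functions of $x$, and two methods are available for them. \emph{Input perturbation} evaluates the queries at the noisy vector. Its error is of order $\sqrt d$, because a nonlinear query can detect the length of the noise. \emph{Output perturbation} adds fresh noise to each of the $k$ answers, and has error of order $\sqrt k$. For general low-sensitivity queries this last bound is optimal~\cite{BUV14,SU16}. It is thus natural to ask whether Euclidean geometry helps at all once linearity is gone.

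In this work we answer this question and determine the optimal error. It lies at the geometric mean of the linear and the general case: it grows like $\min\{k,d\}^{1/4}$. To our knowledge, this is the first mechanism to beat the square root for general Lipschitz queries on unbounded inputs, and the first polynomial lower bound for the problem.\footnote{We know of no place where the question is stated as a conjecture. The state of the art against which we compare is recalled in Theorem~\ref{thm:baseline}.}

\mypar{The Algorithms.} Our first algorithm keeps a secret working copy $z$ of the input. It replaces each query by a smooth approximation $g$, draws $\xi\sim\N(0,1)$, and then
\begin{equation}\label{eq:gauss}
\text{publishes } g(z)+\tau\xi,\qquad\text{and sets } z\leftarrow z+\tfrac{\eta}{\tau}\,\xi\,\nabla g(z).
\end{equation}
The same $\xi$ is used in both places, so the copy takes a gradient step toward the answer just given. Algorithm~\ref{alg:move} states this rule for a general one-parameter exponential family. Rule~\eqref{eq:gauss} is the case $\pi_t=\N(0,1)$, with the output multiplied by $\tau$.

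\begin{algorithm}[ht]
\caption{Measuring a moving copy of the input.}\label{alg:move}
\begin{algorithmic}
\STATE \textbf{Input:} $x\in\R^d$ and parameters $\tau,\eta,\lambda>0$.
\STATE $z_0\leftarrow x$.
\FOR{$t=1,2,\dots$}
\STATE Receive a $\lambda$-smooth function $g_t$ and a tame measure $\pi_t$ (see Section~\ref{sec:prelim}).
\STATE Set $\vartheta_t\leftarrow g_t(z_{t-1})/\tau$. Sample $a_t$ with density proportional to $e^{a\vartheta_t}$ relative to $\pi_t$.
\STATE \textbf{Publish} $a_t$. Let $\xi_t$ be $a_t$ minus the mean of the distribution it was drawn from.
\STATE $z_t\leftarrow z_{t-1}+\frac{\eta}{\tau}\,\xi_t\,\nabla g_t(z_{t-1})$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

Our second algorithm is meant for $k\gg d$. It is the median mechanism of Roth and Roughgarden~\cite{RR10}, except that its comparisons with the data are made by Algorithm~\ref{alg:move}. Its parameters are set in Section~\ref{sec:many}.

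\begin{algorithm}[ht]
\caption{Answering many queries by halving.}\label{alg:halve}
\begin{algorithmic}
\STATE \textbf{Input:} $x\in\R^d$; parameters $\sigma,R,r,\tau,\eta,\lambda$; a measure $\pi^*$ on $\{-1,0,1\}$.
\STATE Publish $\tilde x\sim\N(x,\sigma^2I)$. Let $S$ be a minimum-size $r$-net of the ball of radius $R$ around $\tilde x$.
\STATE Start Algorithm~\ref{alg:move} on $x$.
\FOR{each query $f$, with $\lambda$-smooth approximation $g$}
\REPEAT
\STATE If $S$ is empty, answer $0$ to this and all later queries, and halt.
\STATE Let $\mu$ be a median of $f$ on $S$. Submit $(g-\mu,\pi^*)$ to Algorithm~\ref{alg:move} and receive $a$.
\STATE If $a=1$, delete from $S$ all $y$ with $f(y)\le\mu$. If $a=-1$, delete all $y$ with $f(y)\ge\mu$.
\UNTIL{$a=0$}
\STATE \textbf{Answer} $\mu$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

\mypar{Our Contribution and Organization.} In Section~\ref{sec:comp} we prove a composition theorem for Algorithm~\ref{alg:move}. Usually each answer is charged for its worst-case privacy loss. Here the losses are all paid from one potential, the squared distance between the working copies of two neighboring inputs. As a result, noise of order $k^{1/4}$ suffices for $k$ adaptive queries, independently of the dimension.

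In Section~\ref{sec:many} we analyze Algorithm~\ref{alg:halve}. The composition theorem charges a measurement by its variance, and all but $O(d\log 2d)$ of the comparisons in Algorithm~\ref{alg:halve} return $0$. This gives error $\tilde O(d^{1/4})$ for any polynomial, or even quasi-polynomial, number of queries.

In Section~\ref{sec:lower} we give the matching lower bound, including its dependence on $\epsilon$ and $\delta$. We also show that every mechanism satisfying concentrated differential privacy~\cite{BS16}, and hence every mechanism satisfying Gaussian differential privacy~\cite{DRS22}, has error of order $\sqrt{\min\{k,d\}}$. The improvement is therefore out of reach of any analysis carried out in those frameworks. Proofs appear in the appendices.

\mypar{Discussion.} Neighbors at Euclidean distance one are also the setting of metric privacy~\cite{CABP13}, location privacy~\cite{ABCP13} and certified robustness~\cite{LAGHJ19}. The closest earlier work we know is that of Liang and Yi~\cite{LY23}, who answer Lipschitz queries by composing Gaussian mechanisms under a concentrated form of metric privacy, with square-root growth. Composition of arbitrary mechanisms cannot do better~\cite{KOV15}. We avoid this barrier because our measurements share a hidden state. General methods for many queries~\cite{RR10,HR10,DRV10} have error that grows with the number of records or with the square root of the description length of the input, which here is again $\sqrt d$. Huang and Roth~\cite{HR14} also use metric structure, but their queries are linear in the database.

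Several ingredients come from elsewhere. That contraction of a hidden state can pay for privacy is the idea behind amplification by iteration~\cite{FMTT18}. There the state consists of model parameters, whereas we move the data itself, as a measurement moves a quantum state in the work of Aaronson and Rothblum~\cite{AR19}. For linear queries, \eqref{eq:gauss} is a constant-gain Kalman filter in innovation form. The total displacement of the copy is a Gaussian combination of data-dependent vectors, as in the projection mechanism of Blocki et al.~\cite{BBDS12}. The smoothing is due to Lasry and Lions~\cite{LL86}. Our lower bound is a reconstruction attack~\cite{DN03}. It uses codes and Lipschitz extension as De~\cite{De12} does, group privacy to obtain the dependence on $\delta$ as Steinke and Ullman~\cite{SU16} do, and random cosine features~\cite{RR07}.

\section{Preliminaries and Background on Lipschitz Queries}\label{sec:prelim}

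\mypar{Notation.} The norm $\|\cdot\|$ is Euclidean. We assume $0<\epsilon\le1$ and $0<\delta\le1/20$, and throughout the paper we write
\[
\ell=\ln(4/\delta),\qquad m=\min\{k,d\}.
\]
The notations $\tilde O$ and $\tilde\Theta$ hide powers of $\log(kd/\delta)$.

\mypar{Smooth Functions.} We call $g:\R^d\to\R$ \emph{$\lambda$-smooth} if it is $1$-Lipschitz and differentiable, and $\nabla g$ is $(1/\lambda)$-Lipschitz. Such a function satisfies
\begin{equation}\label{eq:taylor}
|g(z)-g(z')-\ip{\nabla g(z')}{z-z'}|\le\|z-z'\|^2/(2\lambda).
\end{equation}

\begin{lemma}[\cite{LL86}]\label{lem:smooth}
For every $1$-Lipschitz $f:\R^d\to\R$ and every $\lambda>0$ there is a $\lambda$-smooth $g$ with $|f-g|\le\lambda$ everywhere.
\end{lemma}

It is essential that this lemma has no dependence on $d$. We recall its proof in Appendix~\ref{apx:prelim}.

\mypar{Exponential Families.} For a probability measure $\pi$ on $\R$, put $\Lambda(\vartheta)=\ln\int e^{a\vartheta}\pi(da)$. The distribution $e^{a\vartheta-\Lambda(\vartheta)}\pi(da)$ has mean $\Lambda'(\vartheta)$ and variance $\Lambda''(\vartheta)$. We call $\pi$ \emph{tame} if $\Lambda$ is finite everywhere and
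\[
\Lambda''(\vartheta)\le1,\qquad \Lambda''(\vartheta+s)\le2\Lambda''(\vartheta)\qquad\text{for all }\vartheta\in\R,\ |s|\le\tfrac14 .
\]
The standard Gaussian is tame, since it has $\Lambda''\equiv1$. So is every measure on $[-1,1]$: its variance is at most $1$, its third central moment satisfies $|\Lambda'''|\le2\Lambda''$, and $e^{1/2}<2$.

\mypar{Differential Privacy.} Inputs $x,x'\in\R^d$ are \emph{neighbors} if $\|x-x'\|\le1$. An analyst asks $k$ queries $f_1,\dots,f_k:\R^d\to\R$, each $1$-Lipschitz, and may choose each one (measurably) after seeing the earlier answers. It suffices to consider deterministic analysts.

\begin{definition}[\cite{DMNS06,DKMMN06}]
A mechanism is \emph{$(\epsilon,\delta)$-differentially private} if, for every analyst and all neighbors $x,x'$, the laws $P$ and $P'$ of its outputs satisfy $P(E)\le e^\epsilon P'(E)+\delta$ for every event $E$.
\end{definition}

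We use three standard facts~\cite{DR14}. It is enough to show that the privacy loss $\ln(dP/dP')$ exceeds $\epsilon$ with $P$-probability at most $\delta$. Privacy parameters add under sequential composition. For an integer $\Delta\ge1$, inputs at distance at most $\Delta$ satisfy the \emph{group privacy} inequality
\begin{equation}\label{eq:group}
P(E)\le e^{\Delta\epsilon}P'(E)+\delta e^{\Delta\epsilon}/\epsilon .
\end{equation}
A mechanism satisfies \emph{$\rho$-zCDP} if the R\'enyi divergence of each order $s>1$ between $P$ and $P'$ is at most $\rho s$ for neighbors. Inputs at distance at most an integer $\Delta$ then satisfy $\mathrm{KL}(P\|P')\le\rho\Delta^2$~\cite{BS16}.

\mypar{Background on Lipschitz Queries.} A mechanism with answers $\hat f_1,\dots,\hat f_k$ is \emph{$\alpha$-accurate} if, for every input and every analyst,
\[
\Pr\Big[\frac1k\sum_{t=1}^k|\hat f_t-f_t(x)|\le\alpha\Big]\ge\frac9{10}.
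\]
Let $\alpha^*(k,d,\epsilon,\delta)$ be the infimum of all $\alpha$ for which some $(\epsilon,\delta)$-differentially private mechanism is $\alpha$-accurate. The following known bounds are the ones we set out to improve.

\begin{theorem}[see \cite{DR14}]\label{thm:baseline}
Adding Laplace noise to the answers, Gaussian noise to the answers, or Gaussian noise to the input gives, respectively, the three terms of
\[
\alpha^*(k,d,\epsilon,\delta)=O\big(\min\{k,\ \sqrt{k\ell},\ \sqrt{d\ell}\}/\epsilon\big).
\]
\end{theorem}

\section{Composition over a Moving Input}\label{sec:comp}

In this section we consider Algorithm~\ref{alg:move} interacting, for a bounded number of rounds, with an analyst who chooses the pairs $(g_t,\pi_t)$ adaptively. Let $\Lambda_t$ be the function $\Lambda$ of $\pi_t$. Then
\[
\xi_t=a_t-\Lambda_t'(\vartheta_t),\qquad\text{and we put}\qquad v_t=\Lambda_t''(\vartheta_t).
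\]
The \emph{load} of a run is $\max\{\sum_tv_t,\ \sum_t\xi_t^2\}$. It takes the role that the number of rounds has in ordinary composition. We now state our main theorem.

\begin{theorem}\label{thm:main}
Let $V\ge\ell$, and suppose the parameters of Algorithm~\ref{alg:move} satisfy
\[
\eta=\frac{40\ell}{\epsilon^2},\qquad \tau\ge\frac{32\ell}{\epsilon},\qquad \lambda\tau\ge50\,\eta\sqrt{V\ell}.
\]
Fix an analyst for whom, on every input, the load is at most $V$ with probability at least $1-\delta/4$. Then:
\begin{enumerate}
\item[(i)] the published transcript is $(\epsilon,\delta)$-differentially private;
\item[(ii)] on every input, with probability at least $1-\delta/2$, we have $\|z_t-x\|\le\lambda$ for all $t$.
\end{enumerate}
\end{theorem}

The point is that $\sqrt V$ bounds the \emph{product} $\lambda\tau$. Ordinary composition requires $\tau$ itself to be of order $\sqrt V$.

To give an overview of the proof, take $\epsilon$ and $\delta$ constant. Run the algorithm on two neighbors and condition both runs on the same transcript. Let $u$ be the difference between their working copies. In the Gaussian case, a round has expected privacy loss about $\ip{\nabla g}{u}^2/\tau^2$. Both copies step toward the same published answer, and this reduces $\|u\|^2$ by about $\eta$ times the same quantity. If the queries were linear, the total loss would thus be about $\|u_0\|^2/\eta$, however many queries were asked. For nonlinear queries the two gradients differ, by at most $\|u\|/\lambda$. This difference is multiplied by a \emph{centered} random variable, so its effects on $u$ accumulate as a martingale. After load $V$ they have relative size $\eta\sqrt V/(\lambda\tau)$, which is small by assumption. The full proof is in Appendix~\ref{apx:main}.

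\subsection{Setting the Value of $\tau$, Deriving a Bound on the Error}

Smoothing costs an error of $\lambda$ and noise costs an error of $\tau$, so we take them equal.

\begin{corollary}\label{cor:k}
Let $\eta=40\ell/\epsilon^2$ and $\tau=\lambda=45(2k+3\ell)^{1/4}\ell^{3/4}/\epsilon$. Answer each of $k$ adaptive $1$-Lipschitz queries by rule~\eqref{eq:gauss}, with $g$ given by Lemma~\ref{lem:smooth}. This mechanism is $(\epsilon,\delta)$-differentially private, and
\[
\big(\E|\hat f_t-f_t(x)|^2\big)^{1/2}\le3\tau\qquad\text{for every }t.
\]
Moreover, for $\beta\in(0,1)$, with probability at least $1-\beta-\delta$ all $k$ errors are at most $\tau\big(2+\sqrt{2\ln(2k/\beta)}\big)$.
\end{corollary}

We compare this with Theorem~\ref{thm:baseline}. For $k\ge\ell$ the error is $O(k^{1/4}\ell^{3/4}/\epsilon)$, which improves on Gaussian output perturbation by a factor of order $(k/\ell)^{1/4}$. At $k\approx\ell$ it meets the Laplace bound. Each query requires one value and one gradient of $g$. For convex or concave queries this is a single proximal step (Appendix~\ref{apx:prelim}). For arbitrary queries we make no claim about running time.

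The corollary applies to the usual model of differential privacy through any statistic of bounded $\ell_2$-sensitivity. For example, let the records $(w_i,y_i)\in\R^p\times\R$ have norm at most $1$, and let $M$ be the sum of their outer products. Replacing a record moves $M$ by at most $2$ in Frobenius norm. For any nonempty subset $C$ of the unit ball,
\[
\inf_{\theta\in C}\sum_i(\ip{\theta}{w_i}-y_i)^2=\inf_{\theta\in C}\,(\theta,-1)^{\mathsf T}M\,(\theta,-1)
\]
is a concave, $2$-Lipschitz function of $M$. So the optimal losses of $k\ge\ell$ adaptively chosen constrained regressions can be released with root-mean-square error $O(k^{1/4}\ell^{3/4}/\epsilon)$ each, whatever the number of records or features.

\section{Many Queries in Bounded Dimension}\label{sec:many}

We now turn to the case where $k$ is much larger than $d$. Fix $\beta\in(0,1)$. In Algorithm~\ref{alg:halve} we set
\begin{gather*}
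\sigma=\frac{2\sqrt\ell}{\epsilon},\qquad R=\sigma(\sqrt d+\sqrt{2\ell}),\qquad r=\frac{\ell}{\epsilon},\qquad \eta=\frac{40\ell}{\epsilon^2},\\
T=\lceil d\log_2(11\sqrt d)\rceil+1,\qquad V=6T+4\ell,\qquad \Gamma=\ln\frac{3(k+T)}{\beta},\\
\tau=\max\Big\{\frac{32\ell}{\epsilon},\ \frac{45V^{1/4}\ell^{3/4}}{\epsilon\sqrt\Gamma}\Big\},\qquad \lambda=\Gamma\tau,\qquad \pi^*(a)\propto e^{-4\Gamma|a|}.
\end{gather*}

\begin{theorem}\label{thm:many}
With these parameters, Algorithm~\ref{alg:halve} is $(2\epsilon,2\delta)$-differentially private. For every input and analyst, with probability at least $1-\beta-\delta$, all $k$ answers have error at most
\[
7\lambda=O\Big(\frac{(d\log2d)^{1/4}\,\ell^{3/4}\sqrt{\Gamma}+\ell\,\Gamma}{\epsilon}\Big),\qquad\text{where }\Gamma=O\Big(\log\frac{2kd}{\beta}\Big).
\]
\end{theorem}

Halving $\epsilon$ and $\delta$ gives $(\epsilon,\delta)$-differential privacy and changes only the constants. The running time is exponential in $d$, since the net is stored explicitly.

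The measure $\pi^*$ makes each comparison a soft threshold test. It almost surely returns $0$ when $\mu$ is a good answer, and then has almost no variance. Each nonzero outcome halves $S$, so there are at most $T$ of them. The load is therefore $O(T+\ell)$ rather than $k$. Details appear in Appendix~\ref{apx:many}.

\section{Lower Bounds}\label{sec:lower}

In this section we show that the fourth root cannot be improved. The hard queries are fixed in advance.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ such that, for all $k,d\ge1$ and $\delta\le(\epsilon/100)^2$,
\[
\alpha^*(k,d,\epsilon,\delta)\ge c\,\min\{m,\ m^{1/4}\ell^{3/4}\}/\epsilon .
\]
The bound holds even against a fixed, non-adaptive list of queries.
\end{theorem}

The proof embeds strings of length $n$ so that Hamming distance $H$ becomes Euclidean distance about $\sqrt H$. A random sum of $n$ signs typically has size $\sqrt n$. After truncation at that size, it is Lipschitz for the embedded metric with constant only $O(n^{1/4})$. Accurate answers to enough such queries reconstruct most of the string. The same proof works in the usual model, with $x$ the sum of at least $m/\epsilon$ records from the unit ball; see Appendix~\ref{apx:lower}.

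Combining Theorem~\ref{thm:lower} with Theorem~\ref{thm:baseline}, Corollary~\ref{cor:k} (through Markov's inequality) and Theorem~\ref{thm:many} (with $\beta=1/20$), we obtain the law in the title.

\begin{corollary}\label{cor:law}
Let $\delta\le(\epsilon/100)^2$. If $d\ge k$, then
\[
\alpha^*(k,d,\epsilon,\delta)=\Theta\big(\min\{k,\ k^{1/4}\log^{3/4}(1/\delta)\}/\epsilon\big).
\]
For all $k$ and $d$, $\alpha^*(k,d,\epsilon,\delta)=\tilde\Theta(\min\{k,d\}^{1/4}/\epsilon)$.
\end{corollary}

The exact logarithmic factors for $d<k$ remain open. Our last result shows that the relaxation $\delta>0$ is used in an essential way.

\begin{theorem}\label{thm:zcdp}
There is an absolute constant $c>0$ such that, if $0<\rho\le1$ and $m\ge12800$, every $\alpha$-accurate $\rho$-zCDP mechanism has $\alpha\ge c\sqrt{m/\rho}$.
\end{theorem}

Under zCDP, then, the two Gaussian mechanisms of Theorem~\ref{thm:baseline} are already optimal. Under $(\epsilon,\delta)$-differential privacy they are suboptimal by a polynomial factor.

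\appendix

\section{Omitted Preliminary Details}\label{apx:prelim}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
Define
\[
h(y)=\inf_{w}\Big\{f(y+w)+\frac{\|w\|^2}{4\lambda}\Big\},\qquad
g(z)=\sup_{w}\Big\{h(z+w)-\frac{\|w\|^2}{2\lambda}\Big\}.
\]
Infima and suprema of $1$-Lipschitz functions are $1$-Lipschitz, so $h$ and $g$ are too. Since $s-s^2/(4\lambda)\le\lambda$ and $s-s^2/(2\lambda)\le\lambda/2$ for all $s$, we have $f-\lambda\le h\le f$ and $h\le g\le h+\lambda/2$. Hence $|f-g|\le\lambda$.

The function $g(z)+\|z\|^2/(2\lambda)$ is a supremum of affine functions of $z$, so it is convex. Likewise $h(y)-\|y\|^2/(4\lambda)$ is concave. Expanding the squares gives
\[
g(z)-\frac{\|z\|^2}{2\lambda}=\sup_y\Big\{\Big(h(y)-\frac{\|y\|^2}{4\lambda}\Big)-\frac{\|y-2z\|^2}{4\lambda}\Big\}.
\]
The expression in braces is jointly concave in $(y,z)$, so its supremum over $y$ is concave in $z$. Thus both functions $\|z\|^2/(2\lambda)\pm g(z)$ are convex. This is equivalent to $g$ being differentiable with a $(1/\lambda)$-Lipschitz gradient.
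\end{proof}

If $f$ is convex, $h$ is its Moreau envelope and is already $\lambda$-smooth, so one may use $h$ in place of $g$. For concave $f$, apply this to $-f$.

We also need one martingale inequality. In a run of Algorithm~\ref{alg:move}, a sequence $(c_t)$ is \emph{predictable} if $c_t$ is determined by $a_1,\dots,a_{t-1}$, the input being fixed.

\begin{lemma}\label{lem:mart}
If $(c_t)$ is predictable and $|c_t|\le1/4$, then with probability at least $1-\delta/4$,
\[
\sum_{j\le t}c_j\xi_j\le\ell+\sum_{j\le t}c_j^2v_j\qquad\text{for all }t.
\]
\end{lemma}

\begin{proof}
By tameness and Taylor's theorem,
\begin{equation}\label{eq:cgf}
\Lambda_t(\vartheta_t+c)-\Lambda_t(\vartheta_t)-c\Lambda_t'(\vartheta_t)\le c^2v_t\qquad\text{for }|c|\le\tfrac14.
\end{equation}
The left side is the logarithm of the conditional expectation of $e^{c\xi_t}$ given the past. Therefore $\exp\sum_{j\le t}(c_j\xi_j-c_j^2v_j)$ is a nonnegative supermartingale that starts at $1$. By the maximal inequality, it ever exceeds $e^\ell$ with probability at most $e^{-\ell}=\delta/4$.
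\end{proof}

\section{Composition over a Moving Input}\label{apx:main}

\subsection{Proof of Theorem~\ref{thm:main}}

We may assume the number of rounds is fixed, by padding with rounds in which $\pi_t$ is the point mass at $0$. Put $\kappa=\eta/(\lambda\tau)$. The assumptions give
\begin{equation}\label{eq:params}
\eta\ge1,\qquad \frac{\eta}{\tau^2}\le\frac12,\qquad \kappa^2V\ell\le\frac1{2500},\qquad \kappa\ell\le\frac1{50},
\end{equation}
where the last inequality uses $V\ge\ell$. Let $E_0$ be the event that the run on $x$ has load at most $V$.

\mypar{Two runs with one transcript.} Fix neighbors $x,x'$. The input and the transcript together determine the working copy. Let $z_t$ and $z_t'$ be the copies obtained from $x$ and from $x'$ along the same transcript. The pairs $(g_t,\pi_t)$ depend only on the transcript, so they are common to both runs. All probabilities below refer to the run on $x$, and so do $\vartheta_t$, $\xi_t$ and $v_t$. Write
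\begin{gather*}
u_t=z_t-z_t',\qquad \vartheta_t'=g_t(z_{t-1}')/\tau,\qquad D_t=\vartheta_t-\vartheta_t',\\
\gamma_t=\nabla g_t(z_{t-1}),\qquad \gamma_t'=\nabla g_t(z'_{t-1}).
\end{gather*}
Multiplying the conditional likelihood ratios, the privacy loss is
\begin{equation}\label{eq:loss}
L=\sum_t\big[a_tD_t-\Lambda_t(\vartheta_t)+\Lambda_t(\vartheta_t')\big].
\end{equation}
Call round $t$ \emph{close} if $\|u_j\|\le2$ for all $j<t$. This property is predictable, and round $1$ is close. In a close round,
\begin{equation}\label{eq:close}
|D_t|\le2/\tau\le1/4,\qquad\|\gamma_t-\gamma_t'\|\le2/\lambda .
\end{equation}

\begin{lemma}\label{lem:step}
There is a predictable sequence $(p_t)$ with $|p_t|\le12\kappa$ such that, in every close round,
\[
\|u_t\|^2+\frac{\eta}{2}v_tD_t^2\le\|u_{t-1}\|^2+p_t\xi_t+16\kappa^2v_t+4\kappa^2\xi_t^2 .
\]
\end{lemma}

\begin{proof}
Set $p_t=0$ if round $t$ is not close. Otherwise, drop the subscript $t$ and write $u=u_{t-1}$. By the mean value theorem, tameness and~\eqref{eq:close},
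\[
\Lambda'(\vartheta)-\Lambda'(\vartheta')=\bar vD\qquad\text{for some predictable }\bar v\text{ with }v/2\le\bar v\le\min\{2v,1\}.
\]
The first copy moves by $\frac\eta\tau\xi\gamma$. The second moves by $\frac\eta\tau(a-\Lambda'(\vartheta'))\gamma'=\frac\eta\tau(\xi+\bar vD)\gamma'$. Hence
\begin{equation}\label{eq:u}
u_t=w+\frac\eta\tau\,\xi\,(\gamma-\gamma'),\qquad\text{where } w=u-\frac\eta\tau\,\bar vD\gamma'\text{ is predictable.}
\end{equation}
By~\eqref{eq:taylor}, $\ip{\gamma'}{u}=\tau D-e$ with $|e|\le2/\lambda$. Since $\|\gamma'\|\le1$,
\[
\|w\|^2\le\|u\|^2-2\eta\bar vD^2+2\eta\bar v\,\frac{De}{\tau}+\frac{\eta^2}{\tau^2}\bar v^2D^2 .
\]
The last term is at most $\frac12\eta\bar vD^2$, by~\eqref{eq:params} and $\bar v\le1$. Also $2De/\tau\le D^2/2+2e^2/\tau^2$. Therefore
\[
\|w\|^2\le\|u\|^2-\eta\bar vD^2+\frac{8\eta\bar v}{\lambda^2\tau^2}\le\|u\|^2-\frac\eta2vD^2+16\kappa^2v,
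\]
where the second step uses $v/2\le\bar v\le2v$ and $\eta\le\eta^2$.

Next, $\|w\|\le2+2\eta/\tau^2\le3$. Put $p_t=\frac{2\eta}{\tau}\ip{w}{\gamma-\gamma'}$, so that $|p_t|\le12\kappa$ by~\eqref{eq:close}. Squaring~\eqref{eq:u} gives $\|u_t\|^2\le\|w\|^2+p_t\xi+4\kappa^2\xi^2$, and the lemma follows.
\end{proof}

\mypar{The copies stay close.} Apply Lemma~\ref{lem:mart} with $c_t=\ell p_t$. This is allowed, since $|c_t|\le12/50$. Let $E_1$ be the event that its conclusion holds. On $E_0\cap E_1$, for every $t$,
\[
\sum_{j\le t}p_j\xi_j\le1+144\,\ell\kappa^2V\le1.06 .
\]
Suppose round $t$ is close. Then so are all earlier rounds, and summing Lemma~\ref{lem:step} yields, on $E_0\cap E_1$,
\[
\|u_t\|^2+\frac\eta2\sum_{j\le t}v_jD_j^2\le\|u_0\|^2+1.06+20\kappa^2V<3 .
\]
In particular round $t+1$ is close. By induction, on $E_0\cap E_1$ every round is close and
\begin{equation}\label{eq:total}
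\sum_tv_tD_t^2\le6/\eta .
\end{equation}

\mypar{Bounding the privacy loss.} In a close round, \eqref{eq:cgf} with $c=-D_t$ shows that the $t$-th term of~\eqref{eq:loss} is
\[
\xi_tD_t+\big[\Lambda_t(\vartheta_t-D_t)-\Lambda_t(\vartheta_t)+D_t\Lambda_t'(\vartheta_t)\big]\le\xi_tD_t+v_tD_t^2 .
\]
Apply Lemma~\ref{lem:mart} again, with $c_t=4\ell D_t/\epsilon$ in close rounds and $c_t=0$ otherwise. Here $|c_t|\le8\ell/(\epsilon\tau)\le1/4$. Let $E_2$ be the event that its conclusion holds. On $E_0\cap E_1\cap E_2$, by~\eqref{eq:total},
\[
L\le\frac\epsilon4+\Big(\frac{4\ell}{\epsilon}+1\Big)\sum_tv_tD_t^2\le\frac\epsilon4+\frac{5\ell}{\epsilon}\cdot\frac{6\epsilon^2}{40\ell}=\epsilon .
\]
This intersection has probability at least $1-3\delta/4$. As $x,x'$ were arbitrary neighbors, (i) follows.

\mypar{The copy stays near the input.} Let $y_t=(z_t-x)/\lambda$, so that $y_0=0$ and $y_t=y_{t-1}+\kappa\xi_t\gamma_t$. Then
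\[
\|y_t\|^2\le\|y_{t-1}\|^2+2\kappa\ip{y_{t-1}}{\gamma_t}\xi_t+\kappa^2\xi_t^2 .
\]
Apply Lemma~\ref{lem:mart} with $c_t=4\ell\kappa\ip{y_{t-1}}{\gamma_t}$ as long as $\|y_j\|\le1$ for all $j<t$, and $c_t=0$ afterwards. Here $|c_t|\le4/50$. Suppose its conclusion and $E_0$ both hold, which has probability at least $1-\delta/2$. If $\|y_j\|\le1$ for all $j<t$, then
\[
\|y_t\|^2\le\frac1{2\ell}\big(\ell+16\ell^2\kappa^2V\big)+\kappa^2V<1 .
\]
Induction on $t$ proves (ii). \qed

\subsection{Proof of Corollary~\ref{cor:k}}

Here $v_t=1$, and the $\xi_t$ are independent standard Gaussians whatever the analyst does. By~\cite{LM00}, $\sum_t\xi_t^2\le k+2\sqrt{k\ell}+2\ell\le2k+3\ell$ with probability at least $1-e^{-\ell}$. So the load condition of Theorem~\ref{thm:main} holds with $V=2k+3\ell$. Moreover $\tau\ge45\ell/\epsilon$ and
\[
\lambda\tau=2025\,\sqrt V\,\ell^{3/2}/\epsilon^2\ge50\,\eta\sqrt{V\ell}.
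\]
Privacy follows from Theorem~\ref{thm:main}(i).

The $t$-th answer is $g_t(z_{t-1})+\tau\xi_t$, so
\[
|\hat f_t-f_t(x)|\le\lambda+\|z_{t-1}-x\|+\tau|\xi_t| .
\]
The increments of $z_t$ are martingale differences. Hence $\E\|z_{t-1}-x\|^2\le k\eta^2/\tau^2=k\kappa^2\lambda^2\le\lambda^2$, and the triangle inequality in $L_2$ gives the bound $3\tau$. The last assertion follows from Theorem~\ref{thm:main}(ii) and a union bound over the $k$ Gaussian tails. \qed

\section{Many Queries in Bounded Dimension}\label{apx:many}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
\textbf{Counting the tests.} We have $R/r=2\sqrt{d/\ell}+2\sqrt2\le5\sqrt d$. By the volume bound on nets, initially $|S|\le(1+2R/r)^d\le(11\sqrt d)^d$. Each nonzero outcome deletes at least half of $S$. Thus every run has at most $T$ nonzero outcomes and at most $k+T$ tests, regardless of $x$ and $\tilde x$.

\mypar{The load.} Fix $\tilde x$, and let $q_t$ be the conditional probability of $a_t\ne0$ given the past. Then $v_t\le q_t$ and $\xi_t^2\le2|a_t|+2q_t$. The conditional expectation of $e^{-|a_t|}$ is $1-(1-1/e)q_t\le e^{-q_t/2}$. Consequently $\E\exp\sum_t(q_t/2-|a_t|)\le1$. Since $\sum_t|a_t|\le T$, Markov's inequality gives $\sum_tq_t\le2T+2\ell$ with probability at least $1-\delta/4$. On this event the load is at most $6T+4\ell=V$.

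\mypar{Privacy.} The measure $\pi^*$ is tame and $g-\mu$ is $\lambda$-smooth. We have $\tau\ge32\ell/\epsilon$ and $\lambda\tau=\Gamma\tau^2\ge50\eta\sqrt{V\ell}$. For each fixed $\tilde x$, the analyst together with the loop of Algorithm~\ref{alg:halve} forms an analyst for Algorithm~\ref{alg:move}. By Theorem~\ref{thm:main}, the outcomes of the tests are $(\epsilon,\delta)$-differentially private. The answers are functions of these outcomes and of $\tilde x$.

The privacy loss of $\tilde x$ has law $\N(s^2/2,s^2)$ with $s\le\epsilon/(2\sqrt\ell)$. With probability at least $1-e^{-\ell}$ it is at most $s^2/2+s\sqrt{2\ell}\le\epsilon$. Composing the two parts gives $(2\epsilon,2\delta)$-differential privacy.

\mypar{Accuracy.} In a test, $\vartheta=(g(z)-\mu)/\tau$, and the probabilities of $a=1,0,-1$ are proportional to $e^{\vartheta-4\Gamma},\,1,\,e^{-\vartheta-4\Gamma}$. Call the test \emph{misleading} if one of the following occurs:
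\[
a=1\text{ and }\vartheta\le3\Gamma;\qquad a=-1\text{ and }\vartheta\ge-3\Gamma;\qquad a=0\text{ and }|\vartheta|\ge5\Gamma .
\]
Each case has conditional probability at most $e^{-\Gamma}$. So with probability at least $1-3(k+T)e^{-\Gamma}=1-\beta$, no test is misleading. By Gaussian concentration, $\|\tilde x-x\|\le R$ with probability at least $1-\delta/4$. By Theorem~\ref{thm:main}(ii), $\|z_t-x\|\le\lambda$ for all $t$ with probability at least $1-\delta/2$. Assume all three events hold.

The initial net then contains a point $x^*$ with $\|x^*-x\|\le r\le\lambda$. In every test,
\[
|g(z)-f(x)|\le2\lambda\qquad\text{and}\qquad|g(z)-f(x^*)|\le3\lambda .
\]
If $a=1$, then $g(z)-\mu>3\Gamma\tau=3\lambda$. So $f(x^*)>\mu$, and $x^*$ is not deleted. The case $a=-1$ is symmetric. Hence $S$ never becomes empty, and every query ends with an outcome $a=0$. At that moment $|g(z)-\mu|<5\lambda$, so $|f(x)-\mu|<7\lambda$.

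Finally, $V^{1/4}=O(T^{1/4}+\ell^{1/4})$ and $T=O(d\log2d)$, which gives the stated order of $\lambda$.
\end{proof}

\section{Lower Bounds}\label{apx:lower}

\subsection{The Hard Queries}

\begin{lemma}\label{lem:hard}
Let $n,b,\Delta$ be positive integers with $m\ge400nb$. There are a code $\mathcal C\subseteq\{0,1\}^b$ with $|\mathcal C|\ge e^{b/8}$, points $x(s)\in\R^d$ for $s\in\mathcal C^n$, and $1$-Lipschitz functions $f_1,\dots,f_k:\R^d\to\R$ with the following properties.
\begin{enumerate}
\item[(a)] If $s,s'$ differ in one of their $n$ positions, then $\|x(s)-x(s')\|\le\Delta$.
\item[(b)] If $s,s'$ differ in at least $n/2$ positions, then $\frac1k\sum_{q}|f_q(x(s))-f_q(x(s'))|\ge\Delta n^{1/4}/40$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal C$ be a maximal code with minimum distance at least $b/4$. The Hamming balls of radius $b/4$ around its words cover the cube. By Hoeffding's inequality each has at most $2^be^{-b/8}$ points, so $|\mathcal C|\ge e^{b/8}$. Put
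\[
x(s)=\frac{\Delta}{\sqrt b}\,(s_1,\dots,s_n,0,\dots,0).
\]
Property (a) is immediate. If $s,s'$ differ in $H$ positions, then $\|x(s)-x(s')\|\ge\Delta\sqrt H/2$.

Choose independent uniform signs $\omega_{q,i,c}$, for $q\le k$, $i\le n$ and $c\in\mathcal C$, and independent uniform phases $U_q\in[0,2\pi)$. Let
\[
\varphi_q(s)=\cos\Big(U_q+\frac1{\sqrt n}\sum_{i=1}^n\omega_{q,i,s_i}\Big),\qquad f_q(x(s))=\frac{\Delta n^{1/4}}4\,\varphi_q(s).
\]
For every choice of the signs and phases,
\[
|\varphi_q(s)-\varphi_q(s')|\le\min\{2,\ 2H/\sqrt n\}\le2\sqrt H\,n^{-1/4}.
\]
Hence $f_q$ is $1$-Lipschitz on the points $x(s)$. The formula $f_q(y)=\min_s\{f_q(x(s))+\|y-x(s)\|\}$ extends it to a $1$-Lipschitz function on $\R^d$.

Now let $H\ge n/2$. We average first over $U_q$, and then over the $2H$ signs that do not cancel:
\[
\E\big(\varphi_q(s)-\varphi_q(s')\big)^2=1-\cos^{2H}(1/\sqrt n)\ge1-e^{-H/n}\ge1-e^{-1/2}.
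\]
Here we used $0<\cos\theta\le e^{-\theta^2/2}$ on $[0,1]$. The variable $Y_q=|\varphi_q(s)-\varphi_q(s')|$ lies in $[0,2]$, so $\E Y_q\ge\frac12\E Y_q^2>0.196$. The $Y_q$ are independent, and Hoeffding's inequality gives
\[
\Pr\Big[\frac1k\sum_qY_q<0.1\Big]\le e^{-k(0.096)^2/2}\le e^{-k/250}.
\]
There are at most $4^{nb}$ pairs $(s,s')$, and $4^{nb}e^{-k/250}<1$ because $k\ge400nb$. So some choice of signs and phases satisfies (b) for all pairs.
\end{proof}

\mypar{Decoding.} Suppose a mechanism is $\alpha$-accurate with $\alpha<\Delta n^{1/4}/80$, and run it on $x(s)$ with these queries. Let $\hat s$ minimize $\sum_q|\hat f_q-f_q(x(\hat s))|$ over $\mathcal C^n$. With probability at least $9/10$, both $s$ and $\hat s$ fit the answers with average error at most $\alpha$. By (b) and the triangle inequality,
\begin{equation}\label{eq:decode}
\Pr\big[\hat s\text{ and }s\text{ agree in more than }n/2\text{ positions}\big]\ge9/10\qquad\text{for every }s.
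\end{equation}

\subsection{Proof of Theorem~\ref{thm:lower}}

The assumption on $\delta$ gives $\ell>10$. Suppose first that $m\ge8000$, and put
\[
b=\min\{\lceil2\ell\rceil,\lfloor m/400\rfloor\},\qquad n=\Big\lfloor\frac m{400b}\Big\rfloor,\qquad\Delta=\Big\lfloor\frac b{16\epsilon}\Big\rfloor .
\]
Then $20\le b\le3\ell$, $n\ge m/(800b)$ and $\Delta\ge b/(32\epsilon)$. Suppose an $(\epsilon,\delta)$-differentially private mechanism is $\alpha$-accurate with $\alpha<\Delta n^{1/4}/80$. Draw $s$ uniformly from $\mathcal C^n$. By~\eqref{eq:decode}, some position $i$ has $\Pr[\hat s_i=s_i]\ge0.45$.

Let $s^\circ$ be $s$ with its $i$-th entry replaced by a fixed codeword. The output on $x(s^\circ)$ is independent of $s_i$, so it guesses $s_i$ with probability $1/|\mathcal C|$. By (a) and~\eqref{eq:group},
\[
\Pr[\hat s_i=s_i]\le\frac{e^{\Delta\epsilon}}{|\mathcal C|}+\frac{\delta e^{\Delta\epsilon}}{\epsilon}\le e^{-b/16}+\frac{2\sqrt\delta}{\epsilon}\le0.29+0.02 .
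\]
We used $\Delta\epsilon\le b/16\le\ell/2$ and $e^{\ell/2}=2/\sqrt\delta$. This is a contradiction. Therefore
\[
\alpha\ge\Delta n^{1/4}/80=\Omega(b^{3/4}m^{1/4}/\epsilon),
\]
and $b\ge\min\{\ell,m/800\}$ gives the theorem.

If $m<8000$, it suffices to prove $\alpha\ge1/(4\epsilon)$. Let every query be the first coordinate, and compare the inputs $0$ and $(\Delta,0,\dots,0)$ with $\Delta=\lfloor1/\epsilon\rfloor\ge1/(2\epsilon)$. If $\alpha<\Delta/2$, the average answer exceeds $\Delta/2$ with probability at most $0.1$ on the first input and at least $0.9$ on the second. But~\eqref{eq:group} would then give $0.9\le0.1e+e\delta/\epsilon$, which is false. \qed

\medskip
We comment on the usual model of databases. The point $x(s)$ is the sum of $n\Delta\le m/\epsilon$ records from the unit ball: for each $i$, take $\Delta$ copies of $s_i/\sqrt b$ placed in the $i$-th block. Changing one position of $s$ changes $\Delta$ records, so~\eqref{eq:group} applies as before. The two inputs used for $m<8000$ arise in the same way. Padding with zero records, the bound holds for databases of every size at least $m/\epsilon$.

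\subsection{Proof of Theorem~\ref{thm:zcdp}}

Apply Lemma~\ref{lem:hard} with $n=1$, $b=\lfloor m/400\rfloor\ge32$ and $\Delta=\lfloor\sqrt{b/(32\rho)}\rfloor\ge1$. Suppose $\alpha<\Delta/80$. By~\eqref{eq:decode}, a uniform $s\in\mathcal C$ is recovered with probability at least $0.9$.

All the points $x(s)$ are within distance $\Delta$ of one another. So the output laws have pairwise Kullback--Leibler divergence at most $\rho\Delta^2\le b/32$, and this also bounds the mutual information between $s$ and the output. Fano's inequality gives
\[
0.9\le\frac{b/32+\ln2}{\ln|\mathcal C|}\le\frac14+\frac{8\ln2}{32}<0.43,
\]
a contradiction. Hence $\alpha\ge\Delta/80=\Omega(\sqrt{m/\rho})$. \qed

\end{document}
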